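\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amstext,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\VF}{VF}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A characterisation of the density property]{A Stone--Weierstrass theorem for vector fields \\ and a characterisation of the density property}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a Stein manifold of dimension at least 2 has the density property if and only if the Lie algebra generated by its complete vector fields separates points, has irreducible isotropy, and satisfies a convexity condition, and there is no multivalued volume form that all automorphisms preserve up to constants.  It follows that a Stein manifold with the volume density property has the density property as soon as one automorphism has nonconstant Jacobian.  It also follows that a smooth flexible affine variety has the algebraic density property if it is a surface or carries a nontrivial $\mathrm{SL}_2$-action.  As a dynamical application, we obtain the tame closing lemma for automorphisms of $\C^{*n}$.  The main step is a Stone--Weierstrass theorem for Lie algebras of holomorphic vector fields, which we derive from Razmyslov's work on central polynomials.
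\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\noindent
Arosio and L\'arusson have developed a theory of generic holomorphic dynamics on Stein manifolds with many automorphisms \cite{AL2019, AL2020, AL2023, AL2025}.  Outside the volume-preserving case, their theorems on automorphisms assume Varolin's density property, as does much of Anders\'en--Lempert theory, and this property is hard to verify.  Our goal is to determine exactly when it holds.  We show that, beyond three evidently necessary conditions, the only obstruction is an invariant volume.

The standard test case is the torus $\C^{*n}$, $n\geq 2$.  It has the volume density property with respect to the Haar form $\omega=(z_1\cdots z_n)^{-1}dz_1\wedge\cdots\wedge dz_n$ \cite[Corollary 4.5]{Varolin2001}.  Three questions about it are left open in \cite[Remark 1(c)]{AL2020}: whether it has the density property, whether its automorphisms preserve $\omega$ up to sign, and whether they satisfy the tame closing lemma.  (On the first two, see also \cite[Section 2]{FK2022} and \cite{DGWX2026}.)  Our general results show that the first two questions are the same and lead to an answer to the third.

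\begin{theorem}  \label{t:torus}
Let $n\geq 2$.

{\rm (a)}  $\C^{*n}$ has the density property if and only if it has an automorphism $f$ with $f^*\omega\neq\pm\omega$.

{\rm (b)}  Automorphisms of $\C^{*n}$ satisfy the tame closing lemma.
\end{theorem}

We do not decide whether the equivalent conditions in (a) hold.

Part (b) means the following.  Give the automorphism group $\Aut X$ of a complex manifold $X$ the compact-open topology.  For $K\subset X$ compact, let $T_K^+$ and $T_K^-$ be the sets of pairs $(x,g)\in X\times\Aut X$ such that the forward, respectively backward, $g$-orbit of $x$ stays in $K$.  A pair $(p,f)$ is {\it tame} unless it is an interior point of some $T_K^+\cup T_K^-$, but of no $T_L^+$ and no $T_L^-$.  The {\it tame closing lemma} asserts that if $(p,f)$ is tame and $p$ is non-wandering for $f$, then $f$ is a limit of automorphisms for which $p$ is periodic.  It holds on every Stein manifold with the density property \cite[Theorem 2(a)]{AL2020}.

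From now on, $X$ is a connected Stein manifold of dimension $n\geq 2$, and $\VF(X)$ is the Lie algebra of holomorphic vector fields on $X$, with the compact-open topology.  A vector field is {\it complete} if its flow exists for all complex times.  Let $\g_X$ be the closure of the Lie subalgebra generated by the complete fields.  The {\it density property} says that $\g_X=\VF(X)$.  The {\it volume density property}, with respect to a holomorphic volume form, says that the complete divergence-free fields generate a dense subalgebra of the algebra of all divergence-free fields.

Fix a hermitian metric on $X$.  For a complex Lie subalgebra $\g$ of $\VF(X)$ and a compact set $K\subset X$, define the hull
\[ \widehat K_\g=\Big\{x\in X : \textrm{there is $C>0$ with } \lVert V(x)\rVert\leq C\sup_K\lVert V\rVert \textrm{ for all } V\in\g \Big\}. \]
We call $\g$
\begin{itemize}
\item  {\it separating} if for all distinct $x,y\in X$, some field in $\g$ vanishes at $x$ but not at $y$;
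\item  {\it irreducible} if for every $x\in X$, the linear parts of the fields in $\g$ that vanish at $x$ act irreducibly on $T_xX$;
\item  {\it convex} if $\widehat K_\g$ is relatively compact for every compact $K$.
\end{itemize}
By an {\it invariant volume} on $X$ we mean a flat holomorphic connection on the canonical bundle of $X$ that is preserved by $\Aut X$.  Equivalently, it is a multivalued holomorphic volume form, defined up to constant factors, which every automorphism preserves up to such factors.  Our main result is the following.

\begin{theorem}  \label{t:characterisation}
A Stein manifold $X$ of dimension at least $2$ has the density property if and only if $\g_X$ is separating, irreducible, and convex, and $X$ has no invariant volume.
\end{theorem}

It rests on an approximation theorem in which completeness plays no role.

\begin{theorem}  \label{t:SW}
Let $X$ be a Stein manifold of dimension at least $2$.  A Lie subalgebra $\g$ of $\VF(X)$ is dense if and only if it is separating and convex and every $2$-jet of a vector field at a point of $X$ is the jet of an element of $\g$.
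\end{theorem}

\begin{remark}
(a)  None of the conditions in Theorem \ref{t:SW} can be omitted.  On $\C^*\times\C$, the fields that are invariant under $(z,w)\mapsto(-z,w)$ fail only the first, the fields that extend to $\C^2$ fail only the second, and the fields that preserve $z^{-1}dz\wedge dw$ fail only the third.

(b)  The closest earlier result is the sufficient condition of Kaliman and Kutzschebauch \cite{KK2008}, along with its variants \cite{Leuenberger2016, AFHKS}.  It is the source of most known examples \cite[Section 2]{FK2022}, including recent ones \cite{Gorai2026, HKR2026}.  It asks for complete fields in a special position, a {\it compatible pair}, from which a single commutator identity produces an $\O(X)$-submodule of $\g_X$.  Among affine surfaces, only $\C^2$ and $\C^*\times\C$ have algebraic compatible pairs \cite[Section 2]{FK2022}.  We keep the idea of looking for a module, but we use a universal identity, which needs no special position.

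(c)  That identity (Proposition \ref{p:central}) comes from Razmyslov's theory of central polynomials, in which he recovers functions from Lie algebras of vector fields \cite{Razmyslov1994}.  We claim no originality for it and include a proof for the reader's convenience.  Our contribution is its use in approximation theory.
\end{remark}

The first consequence of Theorem \ref{t:characterisation} relates the two density properties.

\begin{corollary}  \label{c:alternative}
Let $X$ be a Stein manifold of dimension at least $2$ with the volume density property with respect to $\omega$.  Then exactly one of the following holds.
\begin{itemize}
\item  $X$ has the density property.
\item  Every automorphism of $X$ multiplies $\omega$ by a constant.
\end{itemize}
\end{corollary}

Next let $X$ be a smooth affine variety.  It is {\it flexible} \cite{AFKKZ2013} if locally nilpotent vector fields span every tangent space, and {\it generically flexible} if they span some tangent space.  A flexible variety is {\it homogeneous}, in the sense that $\Aut X$ acts transitively.  We say that $X$ has {\it enough first integrals} if there is a finite morphism $(h_1,\ldots,h_m):X\to\C^m$ such that each $h_j$ is annihilated by a nonzero complete algebraic vector field, which may depend on $j$.  The {\it algebraic density property} says that the complete algebraic fields generate the Lie algebra of all algebraic vector fields.

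\begin{corollary}  \label{c:flexible}
Let $X$ be a generically flexible smooth affine variety of dimension at least $2$.

{\rm (a)}  If $X$ is homogeneous and has enough first integrals, then it has the density property.

{\rm (b)}  If $X$ is flexible and has enough first integrals, then it has the algebraic density property.

{\rm (c)}  If $X$ is a surface, or carries a nontrivial algebraic action of $\mathrm{SL}_2(\C)$, then it has enough first integrals.
\end{corollary}

\begin{remark}
Generically flexible affine surfaces are known as Gizatullin surfaces.  By Corollary \ref{c:flexible}, a smooth one has the density property if and only if it is homogeneous.  Andrist \cite{Andrist2018} proved the density property for those that admit a $\C$-fibration whose only degenerate fibre is reduced.  The statement about $\mathrm{SL}_2(\C)$ covers the affine homogeneous spaces of semisimple groups \cite{KK2017}, and for flexible varieties it dispenses with the compatibility condition studied in \cite{ADFHK}.  We do not know whether every smooth flexible affine variety of dimension at least 2 has enough first integrals.
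\end{remark}

The tame closing lemma, the general density theorem \cite[Corollary 1(a)]{AL2020}, and the description of generic automorphisms in \cite{AL2023} therefore apply to all the varieties in Corollary \ref{c:flexible}(a).

\section{Proofs}
\label{sec:proofs}

\noindent
We begin with the algebraic identity.  Then we prove Theorems \ref{t:SW} and \ref{t:characterisation}, the two corollaries, and lastly Theorem \ref{t:torus}.

In Lemma \ref{l:razmyslov} and Proposition \ref{p:central}, polynomials are associative and have noncommuting variables.  If $a_1,\ldots,a_m$ are elements of a Lie algebra, we write $P(a_1,\ldots,a_m)$ for the operator $P(\ad a_1,\ldots,\ad a_m)$ on that Lie algebra.  Let
\[ \s=\mathfrak{sl}_{n+1}(\C), \qquad N=\dim\s=n^2+2n. \]
A {\it block} is a set of $N$ variables.  The following lemma and its method of proof are Razmyslov's \cite{Razmyslov1994}.

\begin{lemma}  \label{l:razmyslov}
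There is a multilinear polynomial $P$ of positive degree, not identically zero on $\s$, whose variables can be partitioned into blocks such that $P$ is alternating in each block.
\end{lemma}

\begin{proof}
Let $e=(e_1,\ldots,e_N)$ be a basis of $\s$ that consists of hermitian matrices and is orthonormal for the Killing form $\kappa$.  The operators $\ad e_i$ are self-adjoint for the inner product $\tr(ab^*)$ on $\s$.

We first find a multilinear polynomial $f(x;y_1,\ldots,y_m)$ with real coefficients, alternating in a block $x$ and not identically zero on $\s$.  Take linear maps $\Lambda_i:\End\s\to\End\s$ with $\Lambda_i(\ad e_j)=\delta_{ij}I$.  Then
\[ \sum_{\sigma\in S_N}\sgn(\sigma)\,\Lambda_1(\ad e_{\sigma(1)})\cdots\Lambda_N(\ad e_{\sigma(N)})=I. \]
Each $\Lambda_i$ is a sum of maps of the form $T\mapsto BTB'$, so there are $C_0,\ldots,C_N\in\End\s$ with
\[ \sum_{\sigma\in S_N}\sgn(\sigma)\,C_0(\ad e_{\sigma(1)})C_1\cdots(\ad e_{\sigma(N)})C_N\neq 0. \]
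The adjoint representation is irreducible, so by Burnside's theorem the words in $\ad e_1,\ldots,\ad e_N$ span $\End\s$.  Hence we may take the $C_j$ to be such words.  We obtain $f$ by replacing each displayed $\ad e_i$ by $x_i$, and each letter in each $C_j$ by a variable $y_l$ of its own.

Let $f^*$ be $f$ with every monomial written backwards, and put $F=f(x;y)f^*(x';y')$, where $x'$ and $y'$ are new variables.  Summing over all $m$-tuples $e_J$ of basis vectors, we get
\begin{equation}  \label{e:positive}
\sum_J f(e;e_J)f^*(e;e_J)=\sum_J f(e;e_J)\big(f(e;e_J)\big)^*\neq 0.
\end{equation}
It remains to express this sum as the value of a polynomial of the required kind.

Let $G$ be a multilinear polynomial that is alternating in the block $x$.  For new variables $a,b$, set
\[ D_{a,b}G=\sum_{i=1}^N G(x_1,\ldots,[a,[b,x_i]],\ldots,x_N;\ldots). \]
This is again multilinear and alternating in $x$.  Since an alternating $N$-linear map on $\s$ is a multiple of the determinant, on $\s$ we have
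\[ D_{a,b}G=\tr(\ad a\ad b)\,G=\kappa(a,b)\,G. \]
Now single out two variables of $G$ outside $x$, writing $G=G(x;y,y',\ldots)$.  For two new blocks $u$ and $w$, define
\[ G'=\frac1{(N-1)!}\sum_{\sigma,\tau\in S_N}\sgn(\sigma\tau)\,D_{u_{\sigma(2)},w_{\tau(2)}}\cdots D_{u_{\sigma(N)},w_{\tau(N)}}G(x;u_{\sigma(1)},w_{\tau(1)},\ldots). \]
Then $G'$ is multilinear.  It is alternating in $x$, in $u$, in $w$, and in every block of the unlisted variables in which $G$ is alternating.  When we evaluate on $\s$ with $u=w=e$, only the terms with $\sigma=\tau$ survive, and $G'$ becomes $\sum_i G(x;e_i,e_i,\ldots)$.  Starting from $F$, apply this operation to each of the pairs $y_l,y_l'$ in turn.  The resulting polynomial $P$ has $2m+2$ alternating blocks and no other variables, and $P(e,\ldots,e)$ is the operator in \eqref{e:positive}.
\end{proof}

For $d\geq -1$, let $L_d$ be the space of vector fields on $\C^n$ whose coefficients are homogeneous polynomials of degree $d+1$.  We call $d$ their {\it weight}.  We have $[L_d,L_{d'}]\subset L_{d+d'}$ (where $L_{-2}=0$), $\dim L_{-1}=n$, and $L_0\cong\mathfrak{gl}_n$.

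\begin{proposition}  \label{p:central}
There is a multilinear polynomial $Q$ in $r\geq 1$ variables such that for all holomorphic vector fields $V_1,\ldots,V_r$ on an $n$-dimensional complex manifold, the operator $Q(V_1,\ldots,V_r)$ is multiplication by a holomorphic function $\Phi(V_1,\ldots,V_r)$.  The value of this function at a point depends only on the $2$-jets of $V_1,\ldots,V_r$ there, and it is nonzero for some choice of $2$-jets.
\end{proposition}

\begin{proof}
The statement is local, so we work near the origin in $\C^n$.  Take $P$ as in Lemma \ref{l:razmyslov}, a tuple $V$ of vector fields, and one more field $W$.  The vector $(P(V)W)(0)$ is multilinear in the Taylor coefficients of these fields and involves only finitely many of them.  To analyse it, we may assume that each field is a monomial $z^\alpha\partial_j$.  If the vector is nonzero, then the weights of all the fields add up to $-1$, and the monomials in each block are distinct.

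Among $n^2+2n$ distinct monomial fields, at most $n$ have weight $-1$ and at most $n^2$ have weight $0$, so at least $n$ have positive weight.  The total weight of a block is therefore at least $0$, and if it is $0$, then no field in the block has weight greater than $1$.  As $W$ has weight at least $-1$, it follows that $W$ has weight exactly $-1$ and each block has total weight $0$.  Hence, for arbitrary fields,
\[ (P(V)W)(0)=T(V)\,W(0), \]
where the $n\times n$ matrix $T(V)$ depends only on the $2$-jets at $0$ of the fields in $V$.  The same holds at every point.  The infinitesimal projective transformations form a subalgebra of $\VF(\C^n)$ isomorphic to $\s$, so $T$ is not identically zero.

The span $S$ of the values of $T$ is invariant under conjugation, because linear changes of coordinates preserve Lie brackets.  If $S$ consists of scalar matrices, take $Q=P$.  Otherwise $S$ contains $\mathfrak{sl}_n$.  Then the products of two elements of $S$ span the full matrix algebra, since they include all conjugates of the matrix unit $E_{11}=E_{12}E_{21}$.  By the theorem of Formanek and Razmyslov \cite{Formanek1972, Razmyslov1994}, there is a multilinear polynomial $c$ in $k\geq 1$ variables which, when $n\times n$ matrices are substituted for the variables and multiplied as matrices, takes only scalar values, not all zero.  Take $Q=c(P_1P_2,\ldots,P_{2k-1}P_{2k})$, where $P_1,\ldots,P_{2k}$ are copies of $P$ in disjoint sets of variables.
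\end{proof}

We need some facts about jets.  Let $\g$ be a Lie subalgebra of $\VF(X)$, let $x\in X$, and choose coordinates centred at $x$.  Let $\g_d\subset L_d$ consist of the terms of weight $d$ of those fields in $\g$ that have no terms of lower weight.  Then $[\g_d,\g_{d'}]\subset\g_{d+d'}$, and $\g$ realises all $k$-jets at $x$ if and only if $\g_d=L_d$ for all $d<k$.  For $d\geq 1$, the $\mathfrak{gl}_n$-module $L_d$ is the direct sum of two non-isomorphic irreducible modules: the divergence-free fields $L_d'$ and the multiples $L_d''$ of the Euler field $E=\sum z_j\partial_j$.

We also use the following theorem of \'E.~Cartan; see \cite{GQS1967}.  Let $\mathfrak h$ be a complex Lie subalgebra of $L_0$ that acts irreducibly on $\C^n$.  Suppose that for every $d$, there is a nonzero field in $L_d$ all of whose partial derivatives of order $d$ lie in $\mathfrak h$.  Then $\mathfrak h$ is $\mathfrak{gl}_n$ or $\mathfrak{sl}_n$, or else $n\geq 4$ and $\mathfrak h$ is the symplectic algebra $\mathfrak{sp}_n$ of a constant symplectic form or its extension $\mathfrak{csp}_n=\mathfrak{sp}_n\oplus\C E$.

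\begin{lemma}  \label{l:jets}
{\rm (a)}  If $\g$ realises all $2$-jets at $x$, then it realises all $3$-jets at $x$.

{\rm (b)}  Let $\g$ be separating, irreducible, and convex.  Then $\g$ spans $T_xX$, and $\g_0$ is one of the four algebras in Cartan's theorem.  Moreover, either $\g_1\subset L_1'$ or $\g$ realises all $2$-jets at $x$.
\end{lemma}

\begin{proof}
(a)  The submodule $\g_2$ of $L_2$ contains $[z_1^2\partial_1,z_1^2\partial_2]=2z_1^3\partial_2$, which lies in $L_2'$, and $[z_2^2\partial_1,z_1^2\partial_1]=2z_1z_2^2\partial_1$, which does not.  Hence $\g_2=L_2$.

(b)  The subspace $\g_{-1}$ is $\g_0$-invariant, and it is nonzero since $\g$ is separating.  Thus $\g_{-1}=L_{-1}$, so the first-order partial derivatives of a field in $\g_d$ lie in $\g_{d-1}$.  If some $\g_d$ were zero, then all later ones would be too, and $\g$ would be finite-dimensional by the identity theorem.  Then $\widehat K_\g=X$ for every compact $K$ with nonempty interior, contradicting convexity.  So no $\g_d$ is zero, and Cartan's theorem applies to $\g_0$.

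Suppose that $Z\in\g_1$ has nonzero divergence.  Then some $\partial_jZ\in\g_0$ has nonzero trace, so $\g_0$ is $\mathfrak{gl}_n$ or $\mathfrak{csp}_n$.  In the latter case, the symplectic form $\sigma$ satisfies $\mathscr L_Z\sigma=\ell\sigma$, where $\ell=\frac2n\dv Z$ is a nonzero linear function.  Applying $d$ gives $d\ell\wedge\sigma=0$, which is impossible for $n\geq 4$.  Hence $\g_0=\mathfrak{gl}_n$, and $\g_1$ is $L_1$ or $L_1''$.

Suppose that $\g_1=L_1''$ and let $Y\in\g_2$.  Each $\partial_jY$ is a multiple of $E$, so $Y=qE$ for a quadratic form $q$ by Euler's identity.  Since $\partial_jY=(\partial_jq)E+q\partial_j$, the field $q\partial_j$ is a multiple of $E$.  As $n\geq 2$, this forces $q=0$.  Thus $\g_2=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:SW}]
Suppose that $\g$ is dense.  Then it realises arbitrary jets at finitely many points, because $\VF(X)$ does.  Also, the inequality in the definition of $\widehat K_\g$ extends to all of $\VF(X)$.  Applying it to $f^kV$, where $f\in\O(X)$, $V(x)\neq 0$, and $k\to\infty$, we see that $\widehat K_\g$ lies in the $\O(X)$-hull of $K$.  So the three conditions are necessary.

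Conversely, assume the three conditions and consider the unital algebra
\[ A=\{f\in\O(X) : f\g\subset\g\}. \]
The identity $(Vf)W=[V,fW]-f[V,W]$ shows that
\begin{equation}  \label{e:stable}
Vf\in A \quad\textrm{for all } V\in\g,\ f\in A.
\end{equation}

\smallskip\noindent
{\bf Step 1.}  {\it Functions in $A$ give local coordinates at every point $x$.}  By Proposition \ref{p:central}, $\Phi(V)\in A$ for every $V\in\g^r$.  The differential $d_x\Phi(V)$ depends only on the $3$-jets of the fields at $x$, and these are arbitrary by Lemma \ref{l:jets}(a).  In a chart centred at $x$, we thus obtain every covector $d_0\Phi(V)$ with $V\in\VF(\C^n)^r$.  This set of covectors is invariant under $\mathrm{GL}_n(\C)$, so it suffices to show that it is not $\{0\}$.  Choose $V\in\VF(\C^n)^r$ such that $\Phi(V)$ is nonzero at one point and the $2$-jet of $V_1$ vanishes at another.  Then $\Phi(V)$ is not constant, and after a translation, $d_0\Phi(V)\neq 0$.

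\smallskip\noindent
{\bf Step 2.}  {\it $A$ separates points.}  Suppose that $x\neq y$ and $f(x)=f(y)$ for all $f\in A$.  Take $V\in\g$ with $V(x)=0$ and $V(y)\neq 0$.  By \eqref{e:stable}, $Vf(y)=Vf(x)=0$ for all $f\in A$, contradicting Step 1.

\smallskip\noindent
{\bf Step 3.}  {\it For every compact $K\subset X$, the closed set
\[ \widehat K_A=\Big\{x\in X : \lvert f(x)\rvert\leq\sup_K\lvert f\rvert \textrm{ for all } f\in A\Big\} \]
is compact.}  Let $x\in\widehat K_A$ and let $f_1,\ldots,f_n\in A$ be local coordinates at $x$.  By \eqref{e:stable}, for all $V\in\g$,
\[ \lvert d_xf_j(V(x))\rvert\leq\sup_K\lvert Vf_j\rvert\leq\sup_K\lVert df_j\rVert\,\sup_K\lVert V\rVert, \qquad j=1,\ldots,n. \]
Hence $\widehat K_A\subset\widehat K_\g$, and $\widehat K_\g$ is relatively compact by assumption.

\smallskip\noindent
{\bf Step 4.}  We conclude by the Oka--Weil method.  Let $K\subset X$ be compact and let $U$ be a relatively compact open neighbourhood of $\widehat K_A$.  By Steps 1--3, there are $f_1,\ldots,f_k\in A$ such that $\max_j\lvert f_j\rvert$ is less than $1$ on $K$ and greater than $1$ on $\partial U$, and $(f_1,\ldots,f_k)$ is an injective immersion on $\overline U$.  This map embeds the neighbourhood $\Omega=\{x\in U:\max_j\lvert f_j(x)\rvert<1\}$ of $K$ as a closed submanifold of the unit polydisc in $\C^k$.  Every holomorphic function on $\Omega$ extends to the polydisc, so on $K$ it is a uniform limit of polynomials in $f_1,\ldots,f_k$.  These belong to $A$.

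Choose $V_1,\ldots,V_l\in\g$ that span the tangent spaces on $\overline U$.  By Cartan's Theorem~B, every $W\in\VF(X)$ can be written on $\Omega$ as $\sum g_iV_i$ with $g_i\in\O(\Omega)$.  Approximating each $g_i$ on $K$ by an element of $A$, we approximate $W$ on $K$ by an element of $\g$.
\end{proof}

The algebra $\g_X$ is invariant under $\Aut X$.  It is also the closed {\it linear} span of the complete fields.  Indeed, if $V$ and $W$ are complete and $\varphi_t$ is the flow of $V$, then $[V,W]=\lim_{t\to 0}(\varphi_t^*W-W)/t$, so the closed span is a Lie algebra.

\begin{proof}[Proof of Theorem \ref{t:characterisation}]
If $X$ has an invariant volume, then every complete field, and hence every field in $\g_X$, has locally constant divergence with respect to each local parallel volume form.  This is not true of every field in $\VF(X)$.  Together with Theorem \ref{t:SW}, this shows that the conditions are necessary.

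Now let $\g=\g_X$ be separating, irreducible, and convex, and suppose that $\g\neq\VF(X)$.  We construct an invariant volume.  By Lemma \ref{l:jets}(b), complete fields span each tangent space.  Composing their flows, we obtain for each $x\in X$ a holomorphic family of automorphisms $\psi_t$, $t\in\C^n$, such that $\psi_0$ is the identity and $t\mapsto\psi_t(x)$ is biholomorphic near $0$.  In particular, $X$ is homogeneous.  If $\g$ realised all $2$-jets at one point, it would do so at every point, and it would equal $\VF(X)$ by Theorem \ref{t:SW}.  So by Lemma \ref{l:jets}(b), $\g_1\subset L_1'$ at every point.

Fix $x\in X$ and a holomorphic volume form $\mu$ near $x$.  For $V\in\g$ with $V(x)=0$, put
\[ c_\mu(V)=d_x(\dv_\mu V)\in T_x^*X. \]
Since $\g_1\subset L_1'$, this depends only on the linear part of $V$, so $c_\mu$ is a linear map $\g_0\to T_x^*X$.  Let $\g_0$ act on $T_x^*X$ by $V\cdot d_xu=d_x(Vu)$.  The usual formulas for the divergence give
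\[ c_\mu([V,W])=V\cdot c_\mu(W)-W\cdot c_\mu(V), \qquad c_{e^u\mu}(V)=c_\mu(V)+V\cdot d_xu. \]
The cocycle $c_\mu$ is a coboundary.  If $\g_0$ is $\mathfrak{sl}_n$ or $\mathfrak{sp}_n$, this is Whitehead's lemma.  Otherwise $E\in\g_0$, and the first formula with $V=E$ reads $c_\mu(W)=W\cdot c_\mu(E)$.  Hence we can choose $\mu$ with $c_\mu=0$.  The $1$-jet at $x$ of such a form is unique up to a constant factor, because no nonzero covector is annihilated by $\g_0$.

Define a connection $\nabla$ on the canonical bundle by declaring that $\nabla\mu$ vanishes at $x$ precisely when $c_\mu=0$.  It is preserved by $\Aut X$, because $\g$ is.  It is holomorphic, because the form $(\psi_t)_*\mu$ defines it at $\psi_t(x)$.  Its curvature is an $\Aut X$-invariant holomorphic $2$-form $R$, so $\mathscr L_VR=0$ for all $V\in\g$.  The kernel of $R$ at a point is therefore $\g_0$-invariant, and $R$ is either zero or everywhere nondegenerate.  In the latter case, $\mu=R^{n/2}$ is a volume form with $\dv_\mu V=0$ for all $V\in\g$.  Then $\nabla\mu=0$ on $X$, so $R=0$, which is absurd.  Thus $\nabla$ is flat.
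\end{proof}

\begin{proof}[Proof of Corollary \ref{c:alternative}]
By hypothesis, $\g_X$ contains all divergence-free fields.  In particular, for every holomorphic $(n-2)$-form $\alpha$ on $X$, it contains the field $V_\alpha$ defined by $V_\alpha\rfloor\omega=d\alpha$.  We can prescribe the jets of $\alpha$ at finitely many points, so $\g_X$ is separating, and at each point the linear parts of its vanishing fields include $\mathfrak{sl}_n$.

Let $x$ lie outside the $\O(X)$-hull of a compact set $K$.  Take $f\in\O(X)$ with $f(x)=1>\sup_K\lvert f\rvert$, and take $\alpha$ with $\alpha(x)=0$ and $d\alpha(x)\neq 0$.  The fields $V_{f^k\alpha}$ all have the same nonzero value at $x$, and they tend to zero on $K$ as $k\to\infty$.  Hence $\g_X$ is convex.

By Theorem \ref{t:characterisation}, the density property fails if and only if $X$ has an invariant volume.  If every automorphism multiplies $\omega$ by a constant, then $\omega$ defines one.  Conversely, let $\nabla$ be an invariant volume and write $\nabla\omega=\theta\otimes\omega$.  Then $\mathscr L_V\theta=0$ for all complete divergence-free $V$, hence for all divergence-free $V$.  At each point, $\theta$ is thus annihilated by $\mathfrak{sl}_n$, so $\theta=0$.  For $f\in\Aut X$, both $\omega$ and $f^*\omega$ are now parallel, so their ratio is constant.
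\end{proof}

\begin{proof}[Proof of Corollary \ref{c:flexible}]
We recall two standard facts about a nonzero locally nilpotent field $V$.  First, there is $s\in\C[X]$ such that $a=Vs$ is a nonzero element of $\ker V$, and then
\begin{equation}  \label{e:slice}
\C[X][1/a]=(\ker V)[1/a][s].
\end{equation}
Second, if $V^2g=0$, then $gV$ is complete, since it is an affine field on each orbit of $V$.

We prove (a) and (b) together.  Let $\g$ be $\g_X$ in case (a), and the Lie algebra generated by the complete algebraic fields in case (b).  In either case, every tangent space is spanned by complete fields in $\g$ whose flows preserve $\g$.  These flows generate a transitive group.

By \eqref{e:slice}, $s$ and the elements of $\ker V$ separate the points of $\{a\neq 0\}$.  If $g$ is one of these functions and $g(x)\neq g(y)$, then the complete field $(g-g(x))V$ vanishes at $x$ but not at $y$.  Any two points of $X$ can be moved simultaneously into $\{a\neq 0\}$ by composing, for generic small times, the flows of fields that span both tangent spaces.  Hence $\g$ is separating.

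Take locally nilpotent fields $V_1,\ldots,V_n$, with $s_i$ and $a_i$ as above, and a point $x$ where the fields are independent and no $a_i$ vanishes.  By \eqref{e:slice}, the covectors $d_xh$ with $h\in\ker V_i$ and $h(x)=0$ fill the annihilator of $V_i(x)$.  The linear parts $V_i(x)\otimes d_xh$ of the complete fields $hV_i$ therefore include all off-diagonal matrix units in the basis $V_1(x),\ldots,V_n(x)$.  By transitivity, $\g$ is irreducible.  Moreover, if $d_xh\neq 0$, the complete field $(s_i-s_i(x))hV_i$ vanishes to second order at $x$, and its quadratic part has divergence $a_i(x)d_xh\neq 0$.  So $\g_1\not\subset L_1'$ at $x$, and hence at every point.

To prove convexity, let $K$ be compact and $x\in\widehat K_\g$.  Let $h\in\C[X]$ be annihilated by a nonzero complete algebraic field $W$.  Then $h^kW$ is complete for all $k\geq 0$.  If $W$ vanishes to order exactly $l\geq 0$ at $x$, there is a product $D$ of $l$ operators from $\ad\g$ with $(DW)(x)\neq 0$.  With $M=\max\{1,\sup_K\lvert h\rvert\}$, we have
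\[ D(h^kW)(x)=h(x)^k(DW)(x), \qquad \sup_K\lVert D(h^kW)\rVert=O(k^lM^k), \]
so $\lvert h(x)\rvert\leq M$.  The proper map $(h_1,\ldots,h_m)$ is thus bounded on $\widehat K_\g$, so $\g$ is convex.  By Lemma \ref{l:jets}(b), $\g$ satisfies the conditions of Theorem \ref{t:SW}.  This proves (a).

In case (b), the algebra $A$ from the proof of Theorem \ref{t:SW} lies in $\C[X]$.  It separates points, so its fraction field is $\C(X)$.  Let $W_j$ be a nonzero complete algebraic field that annihilates $h_j$, and choose $f_j\in A$ with $c_j=W_jf_j\neq 0$.  By \eqref{e:stable},
\[ c_jh_j^k=(h_j^kW_j)f_j\in A \quad\textrm{for all } k\geq 0. \]
Let $b_1,\ldots,b_p$ generate $\C[X]$ as a module over $\C[h_1,\ldots,h_m]$, and take a nonzero $c_0\in A$ with $c_0b_i\in A$ for all $i$.  Then $c_0c_1\cdots c_m\C[X]\subset A$.  So the largest ideal of $\C[X]$ contained in $A$ is nonzero.  It is invariant under a transitive group, so it has no zeros, and $A=\C[X]$.  Thus $\g$ is a $\C[X]$-module that spans every tangent space.  By Nakayama's lemma, it contains all algebraic vector fields.

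(c)  Suppose that $\mathrm{SL}_2(\C)$ acts nontrivially on $X$.  Then $\C[X]$ is a sum of finite-dimensional irreducible representations, so it is spanned by the translates of highest weight vectors.  Each of these is annihilated by a nonzero locally nilpotent field, and finitely many of them embed $X$ as a closed subvariety of an affine space.

Suppose instead that $X$ is a surface.  Take generically independent locally nilpotent fields $V_1,V_2$ and nonconstant $h_i\in\ker V_i$.  Then $V_1h_2\neq 0$ and $V_2h_1\neq 0$, and $h_1,h_2$ are algebraically independent.  Let $B$ be the integral closure of $\C[h_1,h_2]$ in $\C(X)$.  We need to show that $\C[X]\subset B$, that is, that the valuation $v$ of each height one prime of $B$ is nonnegative on $\C[X]$.  One of $h_1,h_2$, say $h_1$, is transcendental over $\C$ in the residue field.  Then $v$ is trivial on $\C(h_1)$, and hence on the fraction field $F$ of $\ker V_1$, which is algebraic over $\C(h_1)$.  By \eqref{e:slice}, $\C[X]\subset F[s_1]$.  Since $h_2$ has positive degree in $s_1$ and $v(h_2)\geq 0$, we get $v(s_1)\geq 0$.  So $v\geq 0$ on $F[s_1]$.
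\end{proof}

\begin{proof}[Proof of Theorem \ref{t:torus}]
Let $X=\C^{*n}$.  If $f\in\Aut X$ and $f^*\omega=c\,\omega$ for a constant $c$, then integration over a generator of $H_n(X,\mathbb Z)\cong\mathbb Z$ gives $c=\pm1$.  So (a) follows from Corollary \ref{c:alternative}.

If $X$ has the density property, then (b) holds by \cite[Theorem 2(a)]{AL2020}.  By (a), we may therefore assume that every automorphism preserves $\omega$ up to sign, and hence preserves the Haar measure.  We show that then {\it every} $f\in\Aut X$ is a limit of automorphisms for which a given point $p$ is periodic.  When $f^*\omega=\omega$, this also follows from the genericity of chaos proved in \cite{AL2025}.  The argument below covers both signs.  It follows the plan of Forn\ae ss and Sibony \cite{FS1997}, as adapted in \cite{AL2020}.

We may assume that $p$ is not periodic for $f$.  Let $K$ be a large holomorphically convex compact set with $p$ in its interior.

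\smallskip\noindent
{\bf Step 1.}  {\it There are pairs $(q,g)$ arbitrarily close to $(p,f)$ such that the forward $g$-orbit of $q$ leaves $K$.}

Suppose not.  The compact set $H=\bigcap_{j\geq 0}f^{-j}(K)$ is holomorphically convex, and its interior $U$ contains $p$.  If $L\subset U$ is compact, then small translates of $L$, and hence of its hull, lie in $H$.  So $U$ is Stein and Runge.  The subset $f(U)$ of $U$ has full measure, so $U\subset f(H)$, and hence $f(U)=U$.  Let $\Omega$ be the union of the components of $U$ that meet the orbit of $p$.  They are finite in number, since they have equal measure.  Every limit of iterates of $f$ on $\Omega$ preserves $\omega$ up to sign.  By theorems of H.~Cartan \cite[Chapters 5 and 9]{Narasimhan1971}, the automorphisms of a bounded domain form a Lie group, and a nondegenerate limit of automorphisms is an automorphism.  So the closure $G$ of $\{f^j:j\in\mathbb Z\}$ in $\Aut\Omega$ is a compact abelian Lie group.  It is infinite, as $p$ is not periodic.  Let $\xi$ generate a nontrivial $1$-parameter subgroup of $G$.  Then $\xi$ is a $G$-invariant, divergence-free holomorphic vector field on $\Omega$.

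For $V\in\VF(X)$, let $\overline V=\int_G\gamma^*V\,d\gamma$ be its average on $\Omega$.  If $V$ is complete, with flow $\varphi_t$, then for $x$ near $p$ and small $t$, all the points $(\varphi_t\circ f)^j(x)$ lie in $K$.  By the Cauchy estimates, the vectors
\[ \frac{\partial}{\partial t}(\varphi_t\circ f)^j(x)\bigg\vert_{t=0}=d_xf^j\bigg(\sum_{i=1}^j\big((f^i)^*V\big)(x)\bigg), \qquad j\geq 1, \]
are bounded.  The maps $(d_xf^j)^{-1}$ are bounded too, and the powers of $f$ are equidistributed in $G$.  Dividing by $j$, we see that $\overline V=0$ near $p$, and hence on $\Omega$.  By linearity and continuity, $\overline V=0$ for all $V\in\g_X$, in particular for all divergence-free $V$.  We will contradict this by approximating $\xi$.

Take a smooth, $G$-invariant, strictly plurisubharmonic exhaustion $\rho$ of $\Omega$, and a $G$-orbit $Z$ on which $\rho$ attains its minimum.  Let $\chi\geq 0$ be smooth, with zero set $Z$, and constant outside a compact subset of $\Omega$.  For small $\epsilon>0$, $Z$ is the minimum set of the strictly plurisubharmonic exhaustion $\rho+\epsilon\chi$.  So $Z$ is totally real and holomorphically convex in $\Omega$, hence in $X$.

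We claim that the class of $\xi\rfloor\omega$ in $H^{n-1}(Z,\C)$ comes from $H^{n-1}(X,\C)$.  If $\dim Z<n$, the form vanishes on $Z$, because $\xi$ is tangent to $Z$.  If $\dim Z=n$, each component of $Z$ is a torus on which $\omega$ is a nonzero invariant form, so $\omega$ has a nonzero integral over it.  By Oka--Weil approximation of locally constant functions on $Z$, the restriction map $H^n(X,\C)\to H^n(Z,\C)$ is surjective.  Hence $Z$ is a single torus and this map is an isomorphism.  Both cohomology rings are exterior algebras on $n$ generators of degree $1$, so restriction is an isomorphism in every degree.  This proves the claim.

On a small Stein Runge neighbourhood of $Z$, we can therefore write $\xi\rfloor\omega=\beta+d\alpha$, where $\beta$ is a closed holomorphic form on $X$ and $\alpha$ is holomorphic.  Approximating $\alpha$ by forms on $X$, we obtain divergence-free fields $V_k$ on $X$ that converge to $\xi$ on a $G$-invariant neighbourhood of $Z$.  There, $\xi=\lim\overline{V_k}=0$.  Since $Z$ meets every component of $\Omega$, we get $\xi=0$, which is a contradiction.

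\smallskip\noindent
{\bf Step 2.}  Take $(q,g)$ as in Step 1.  The forward $g$-orbit of every point near $q$ leaves $K$.  By Poincar\'e recurrence, almost every point whose backward $g$-orbit stays in $K$ also has its forward orbit in $K$.  After moving $q$ slightly, we may thus assume that both orbits of $q$ leave $K$.  Let $k,l\geq 1$ be minimal with $g^k(q)\notin K$ and $g^{-l}(q)\notin K$.

By the volume density property, any point outside $K$ can be moved to any other by an automorphism that is arbitrarily close to the identity on $K$ and fixes a given finite subset of $K$ \cite[Theorem 2]{Varolin2000}.  Let $h$ be such an automorphism, taking $g^k(q)$ to $g^{-l}(q)$ and fixing $g^j(q)$ for $-l<j<k$.  Then $q$ is periodic for $h\circ g$.  Conjugating by the small translation that takes $q$ to $p$, we obtain an automorphism for which $p$ is periodic.  Since $K$ can be arbitrarily large, such automorphisms approximate $f$.
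\end{proof}

\end{document}
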